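\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}

\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\newtheorem*{rem}{Remark}

\def\co{\colon\thinspace}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{C}\mathrm{P}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\KK}{\mathcal K}
\newcommand{\MM}{\mathcal M}
\newcommand{\WW}{\mathcal W}
\newcommand{\DB}{\bar{\partial}}
\newcommand{\xist}{\xi_{\mathrm{st}}}
\newcommand{\ra}{\rightarrow}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Top}{Top}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\Int}{Int}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\ph}{ph}

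\begin{document}

\title[Extending contactomorphisms]{Extending contactomorphisms of spheres
over the ball}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Eliashberg's proof of Cerf's theorem rests on the fact that every
contactomorphism of the standard $3$-sphere extends to a diffeomorphism of
the ball. We prove this for the spheres of dimension
$7$, $13$, $15$, $21$, $23$, $27$, $31$ and~$57$, where it fails for general
diffeomorphisms, by way of a restriction on fillings of the standard sphere
that holds in all dimensions. On $S^{23}$ the extension cannot be made to
depend continuously on the contactomorphism.
\end{abstract}

\maketitle

\section{Introduction}
\label{section:intro}
Two copies of the ball $D^m$, glued along an orientation preserving
diffeomorphism of~$S^{m-1}$, form a homotopy sphere. This sphere is standard
exactly when the diffeomorphism extends over the ball, and the failure to
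extend is recorded by a group~$\Gamma_m$. Cerf's theorem~\cite{cerf68} says
that $\Gamma_4=0$. For even $m\geq 6$, the Pontryagin--Thom construction
embeds $\Gamma_m$ into the cokernel of the $\mathrm{J}$-homomorphism in the
stable stem~$\pi^s_m$, see~\cite{kemi63}.

Eliashberg~\cite{elia92} found a proof of Cerf's theorem in two steps, which
was worked out in full by Geiges--Zehmisch~\cite{geze10}. First, a
diffeomorphism of $S^3$ can be isotoped so as to preserve the standard
contact structure~$\xist$. Secondly, contactomorphisms extend over the ball.
In this dimension the picture is now complete. By Hatcher's
theorem $\Diff(S^3)\simeq\mathrm{O}(4)$, see \cite{hatc83,bakl19}, the
extension can be chosen to depend continuously on the diffeomorphism, and the
first step holds in families by Eliashberg--Mishachev~\cite{elmi21}.

In higher dimensions $\Gamma_{2n}$ is seldom zero, so one of the two steps
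has to fail. As far as we know, it had not been decided in any such dimension
which one does. The question is therefore:
\emph{does every contactomorphism of $(S^{2n-1},\xist)$ extend to a
diffeomorphism of~$D^{2n}$?}

We treat this as a question about fillings. By a {\bf filling} we mean a
compact connected symplectically aspherical manifold $K$ with convex boundary,
\emph{together with} a contactomorphism $\partial K\ra(S^{2n-1},\xist)$. The
Eliashberg--Floer--McDuff theorem \cite[Theorem~1.5]{mcdu91} says that $K$ is
diffeomorphic to a ball, but not that the given map on the boundary extends.
The obstruction to this is the homotopy sphere $\Sigma_K=K\cup D^{2n}$.

\begin{thm}
\label{thm:extension}
Let $2n\in\{8,14,16,22,24,28,32,58\}$. Then every contactomorphism of
$(S^{2n-1},\xist)$ extends to a diffeomorphism of~$D^{2n}$. More generally,
for every filling $K$ the given map $\partial K\ra S^{2n-1}$ extends to a
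diffeomorphism $K\ra D^{2n}$.
\end{thm}

The group $\Gamma_{2n}$ is non-trivial in each of these dimensions. According
to the tables in~\cite{iwx20}, they are all the even dimensions below $80$ in
which it is non-trivial and annihilated by~$2$. By the pseudo-isotopy
theorem~\cite{cerf70}, the contactomorphisms in question are smoothly isotopic
to the identity.

Theorem~\ref{thm:extension} comes from a result that holds in all dimensions.
Write $s\in\pi_4^s(\CP^3)$ for the stable class given by the top cell of the
Segre quadric $\CP^1\times\CP^1\subset\CP^3$, and $\eta\in\pi_1^s$ for the
Hopf class.

\begin{thm}
\label{thm:main}
Let $K$ be a filling of dimension $2n\geq 6$. Then $\Sigma_K$ has a stable
framing whose bordism class $x\in\pi_{2n}^s$ factors stably as
\[ S^{2n}\stackrel{1\wedge s}{\lra}S^{2n-4}\wedge\CP^3\lra S^0.\]
In particular, $\eta x=0$, and $x$ lies in a Toda bracket
$\langle x',\eta,2\rangle$ with $x'\in\pi^s_{2n-2}$ and $\eta x'=0$.
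\end{thm}

\begin{cor}
\label{cor:infinite}
If $2n\equiv 2$ mod~$8$ and $2n\geq 10$, then $\Sigma_K$ has vanishing
$\alpha$-invariant. If $2n=2^j\geq 16$, then $\Sigma_K$ does not represent
Mahowald's class~$\eta_j$. In all these dimensions, therefore, $S^{2n-1}$ has
an orientation preserving diffeomorphism that is not isotopic to a
contactomorphism of~$\xist$.
\end{cor}

We do not answer the question in general. Theorem~\ref{thm:main} places no
restriction on multiples of~$2$, and so none on odd torsion. The first case
left open is whether the exotic $10$-spheres of order three arise from
contactomorphisms of~$S^9$. We do settle the parametric form of the question.
It has a positive answer on~$S^3$, but not in general, not even in a dimension
covered by Theorem~\ref{thm:extension}.

\begin{thm}
\label{thm:family}
There is a continuous family of contactomorphisms of $(S^{23},\xist)$,
parametrised by the Moore space $S^6\cup_7e^7$ and containing the identity,
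that does not extend to a continuous family of diffeomorphisms of~$D^{24}$.
\end{thm}

Thus no construction that depends continuously on the contactomorphism can
extend Eliashberg's second step to all dimensions.

The generalisations and new proofs of the Eliashberg--Floer--McDuff theorem in
\cite{bgz19,zhou26} determine a filling as an abstract manifold, whereas we are
concerned with its boundary identification. The analogue of our question for
compactly supported symplectomorphisms of $\R^{2n}$ is discussed in
\cite{hatr06} and~\cite{cks18}; the latter paper constructs exotic
symplectomorphisms for a non-standard symplectic form. The idea of detecting
exotic spheres by framed moduli spaces of holomorphic curves is due to
Abouzaid~\cite{abou12}, who applied it to Lagrangian submanifolds. In that
setting, restrictions involving $\eta$ were found in \cite{posm24,aack25}.
Our key formula is a version, in stable cohomotopy, of the splitting axiom for
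Gromov--Witten invariants.

For Theorem~\ref{thm:family} we use cotangent lifts of exotic families of
diffeomorphisms, as did Dimitroglou Rizell--Evans~\cite{drev15}; related
families of contactomorphisms have been announced by Eliashberg and Kragh. We
implant these lifts with a twisted framing, as in the Milnor--Munkres pairing
and its unitary version~\cite{cks18}. The use of periodicity to find
exotic families in a fixed dimension follows \cite{bula74,css18}.

The paper is arranged as follows. Section~\ref{section:idea} explains the
strategy and fixes notation, and Section~\ref{section:filling} defines the
class~$x$. The moduli spaces are introduced in Section~\ref{section:conics}.
In Section~\ref{section:extension} we derive Theorems \ref{thm:extension}
and~\ref{thm:main} from a formula for nodal curves, whose proof occupies
Sections \ref{section:compactness} and~\ref{section:transversality}.
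Section~\ref{section:family}, which is independent of the others, proves
Theorem~\ref{thm:family}.

Contactomorphisms are understood to preserve the coorientation. This is no
loss, since complex conjugation reverses it and extends over the ball.

\section{Idea of the proof}
\label{section:idea}
In dimension four, positivity of intersections turns an evaluation map on a
moduli space into a diffeomorphism. In higher dimensions one only obtains maps
of degree one, but these still have a framed bordism class.

Let $W$ be obtained from $\C^n$ by replacing the unit ball with~$K$. To a line
or conic in $\C^n$ we attach the holomorphic curves in $W$ that stay at a
bounded distance from it. As the conic varies, these moduli spaces define a
stable cohomotopy class on the space of conics. When the conic breaks into two
lines, the moduli space becomes a fibre product over $W$ of two moduli spaces
of lines. It is through this fibre product that the smooth structure of $W$
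enters. Comparing the two sides on the top cell of the space of broken conics
gives Theorem~\ref{thm:main}.

Up to the end of Section~\ref{section:transversality} we assume $n\geq 3$.

\subsection{Framed maps}
A {\bf framed map} is a proper smooth map $f\co M\ra B$ of manifolds of equal
dimension with a stable isomorphism $TM\cong f^*TB$. It has a Pontryagin--Thom
class $[f]$ in the unreduced stable cohomotopy ring $\pi^0(B)$, and it induces
a map $f_!\co\pi^0(M)\ra\pi^0(B)$ with $f_!(f^*\gamma)=[f]\cdot\gamma$.
Composition with $f$ corresponds to~$f_!$, transverse pull-back to restriction,
and transverse fibre product to multiplication.

\subsection{Conics}
\label{subsection:conics}
Set $S=\C^{n-2}\cup\{\infty\}=S^{2n-4}$ and
\[ X=\CP^1\times\CP^1\times S\supset\C^n,\qquad P=\CP^3\times S.\]
Points of $X$ are written $z=(z_1,z_2,c)$. For
$p=([a_0:a_1:a_2:a_3],c)\in P$, the {\bf conic} $C_p$ is the curve of bidegree
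$(1,1)$ in $\CP^1\times\CP^1\times\{c\}$ with affine equation
\[ a_0z_1z_2+a_1z_1+a_2z_2+a_3=0.\]
It is either the graph of a M\"obius transformation or the union of the two
{\bf lines} $\CP^1\times\{m_2\}\times\{c\}$ and $\{m_1\}\times\CP^1\times\{c\}$
through a node $m=(m_1,m_2,c)$. In the second case we write $p=\sigma(m)$. The
map $\sigma\co X\ra P$ is the product of a Segre embedding and the identity
of~$S$. Each of the two families of lines is parametrised by
$Y=\CP^1\times S$. The lines through $m$ are given by the projections
$\pr_1,\pr_2\co X\ra Y$.

Near any nodal conic we can write $C_p=\{\zeta_1\zeta_2=t\}$, where $t\in\C$
and the M\"obius function $\zeta_k$ of $z_k$ depend smoothly on~$p$. On the
set $\{a_0\neq 0,\,c\neq\infty\}$ we take $\zeta_k=z_k-m_k$, so that
$(m,t)\in\C^n\times\C$ are coordinates for~$p$. The {\bf neck} of radius
$\rho$ is the part of $C_p$ where $|\zeta_1|,|\zeta_2|\leq\rho$. The
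{\bf waist} is the circle or node where $|\zeta_1|=|\zeta_2|$.

\subsection{The Segre class}
\label{subsection:segre}
Stably we have $\CP^1_+=S^0\vee S^2$. The smash square of the inclusion of
$S^2$ is a stable map $j\co S^4\ra(\CP^1\times\CP^1)_+$. It has degree one on
the top cell, and its composite with either projection to $\CP^1_+$ is zero.
We define $s\in\pi_4^s(\CP^3)$ as its composite with the Segre embedding.

\begin{lem}
\label{lem:toda}
Let $x=d\circ(1\wedge s)$ for a stable map $d\co S^{k-4}\wedge\CP^3\ra S^0$.
Then $\eta x=0$ and $x\in\langle x',\eta,2\rangle$, where $x'\in\pi^s_{k-2}$
is the restriction of $d$ to the bottom cell and $\eta x'=0$.
\end{lem}

\begin{proof}
The class $s$ compresses into $\CP^2=S^2\cup_\eta e^4$, and it has degree $2$
on the $4$-cell because the Segre surface is a quadric. Thus $d|_{\CP^2}$ is
an extension of $x'$ and $s$ is a coextension of~$2$, which gives the Toda
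bracket. The composite $s\circ\eta$ is the image, under the inclusion of the
bottom cell, of an element of $\langle\eta,2,\eta\rangle\subset 2\pi_3^s$,
see~\cite{toda62}. Since $\pi_5^s(\CP^3)=\Z/2$ by~\cite{liul63}, it vanishes.
\end{proof}

\begin{rem}
Since $\CP^3/\CP^1\simeq S^4\vee S^6$, every element of $2\pi^s_k$ factors
through~$s$. This is the limitation mentioned in the introduction.
\end{rem}

\section{Reduction to symplectic fillings}
\label{section:filling}
A contactomorphism $\varphi$ of $(S^{2n-1},\xist)$ makes the standard ball
into a filling~$K$, and $\Sigma_K$ is the twisted sphere defined by~$\varphi$.
So from now on $K$ is an arbitrary filling.

A collar of $\partial K$ is symplectomorphic, by a map inducing the given
contactomorphism, to an inner collar of a star-shaped hypersurface in~$\C^n$.
Attaching the exterior of this hypersurface gives a symplectic manifold
$(W,\omega)$. We enlarge $K$ by a collar and rescale, which does not change
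$\Sigma_K$. Then a neighbourhood of $W\setminus\Int K$ is identified with a
neighbourhood of $\{|z|\geq 1\}$ in~$\C^n$. By the Eliashberg--Floer--McDuff
theorem, $K$ is a ball and $\omega$ is exact.

Choose a compatible almost complex structure $J$ that equals $i$ near
$W\setminus\Int K$, and a smooth map $h\co W\ra\C^n$ that is the identity
there and sends $K$ into~$D^{2n}$.

\begin{lem}
There is a complex trivialisation $\Phi\co(TW,J)\ra\C^n$ that is the standard
one near $W\setminus\Int K$.
\end{lem}

\begin{proof}
The obstruction lies in $\pi_{2n-1}(\mathrm{U}(n))\cong\Z$, and this group
injects into $\pi_{2n-1}(S^{2n-1})$. The image of the obstruction is the
obstruction to extending a constant vector field over $K$ without zeros. By
the Poincar\'e--Hopf theorem this is $\pm(\chi(K)-\chi(D^{2n}))=0$.
\end{proof}

We regard $\Phi$ as a $\C^n$-valued $1$-form on~$W$. It makes $h$ a framed map
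which is the identity outside a compact set. Adding a point at infinity, we
obtain a framed map $\Sigma_K\ra S^{2n}$ whose class we write as
\[ 1+x\in\pi^0(S^{2n})=\Z\oplus\pi^s_{2n}.\]
Pushing forward to a point along the bounding framing of~$S^{2n}$ shows that
$x$ is the bordism class of $\Sigma_K$ for some stable framing.

Let $\widehat W$ be the manifold obtained from $X$ by replacing $D^{2n}$
with~$K$. Then $h$ extends to a framed map $h\co\widehat W\ra X$, which is a
homotopy equivalence. Its class is $1+x$, where $x$ is now pulled back by the
collapsing map $X\ra S^{2n}$.

\section{Holomorphic conics}
\label{section:conics}
Let $C\subset X$ be a line or a conic.

\begin{defn}
A {\bf map over} $C$ is a pair of continuous maps $u\co C\cap\C^n\ra W$ and
$v\co C\ra\C^n$ with $v(z)=h(u(z))-z$ on $C\cap\C^n$. We usually denote the
pair by~$u$. Let $J'$ be an almost complex structure on $W$ equal to $i$
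outside~$K$. We call the map {\bf $J'$-holomorphic} if $u$ is $J'$-holomorphic
and $v$ is holomorphic outside the compact set $u^{-1}(K)$.
\end{defn}

Set $R=12n$.

\begin{prop}
\label{prop:bound}
For any $J'$-holomorphic map over~$C$, the image of $v$ has diameter less
than~$R$.
\end{prop}

\begin{proof}
It suffices to show that each coordinate $v_k$ has oscillation at most $6$ on
each irreducible component $C'$ of~$C$. If $C'$ misses $\C^n$, then $v$ is
constant on~$C'$. Otherwise $u_k=z_k+v_k$ is a continuous map $C'\ra\CP^1$,
and it is holomorphic over $\Delta=\{|\zeta|>1\}\cup\{\infty\}$.

If $z_k$ is constant on~$C'$, the maximum principle shows that either
$|u_k|\leq 1$ or $u_k$ is constant. If not, then $z_k$ is a coordinate
on~$C'$. The map $u_k^{-1}(\Delta)\ra\Delta$ is then proper and has a single
simple pole, so it is biholomorphic. Its inverse is a univalent function
$\zeta-b+O(1/\zeta)$, where $b$ is the value of $v_k$ at $z_k=\infty$. The set
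omitted by such a function lies in the disc of radius $2$ about~$-b$,
see~\cite[Chapter~1]{pomm75}. Hence $|v_k-b|\leq|u_k|+|z_k+b|\leq 3$ wherever
$|u_k|\leq 1$. Elsewhere $v_k$ is holomorphic, so $|v_k-b|\leq 3$ on all
of~$C'$.
\end{proof}

From now on we only consider maps with $|v|<2R$. They are the sections over
$C$ of a submersion $\WW\ra X$. The fibre over $z\in\C^n$ is
$\{y\in W\co|h(y)-z|<2R\}$, and outside the ball of radius $2R+1$ the space
$\WW$ is a product with fibre coordinate $v=h(y)-z$. The form $\Phi$
trivialises the vertical tangent bundle of~$\WW$. This frames the map
\begin{equation}
\label{eqn:W}
(z,v)\co\WW\lra X\times\{|v|<2R\},
\end{equation}
whose transverse restriction to $X\times\{0\}$ is $h\co\widehat W\ra X$.

The next lemma is proved in Section~\ref{section:compactness}.

\begin{lem}
\label{lem:neck}
Fix a compact subset $W_0\subset W$ and a compact family of $\omega$-tame
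almost complex structures. For maps into $W_0$ that are holomorphic for a
member of this family, the following hold.
\begin{itemize}
\item[(a)] Maps from the open unit disc satisfy a uniform gradient bound on
each compact subset.
\item[(b)] For each $\varepsilon>0$ there is a $\rho\in(0,1/2)$ such that, for
$|t|<\rho^2$, any map defined on the neck of radius $1$ in
$\{\zeta_1\zeta_2=t\}$ sends the neck of radius $\rho$ to a set of diameter
less than~$\varepsilon$.
\end{itemize}
\end{lem}

To describe curves near a nodal one by Laurent series, we make the almost
complex structure integrable near the image of the neck. Give $W$ the metric
$|\Phi|^2$ and fix a small $\varepsilon>0$. For nearby points $y,w\in W$ set
\[ \phi(y,w)=\Phi(\exp_w^{-1}y)\in\C^n.\]
Let $\chi(y,w)\in[0,1]$ be a smooth cut-off function, equal to $1$ for
$\dist(y,w)\leq\varepsilon$ and to $0$ for $\dist(y,w)\geq 2\varepsilon$.
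Write $\Phi^y,\Phi^w$ for the pull-backs of $\Phi$ to $W\times W$. For
$\tau\in[0,1]$ define a $1$-form on $W\times W$ by
\[ \Psi_\tau=(1-\tau\chi)\,\Phi^y+\tau\chi\,(d\phi+\Phi^w).\]
Since $d\phi=\Phi^y-\Phi^w$ at points of the diagonal, we have
$\Psi_\tau=\Phi^y+O(\varepsilon)$. For small~$\varepsilon$, moreover,
$\Psi_\tau=\Phi^y$ whenever $y$ or $w$ lies outside~$K$. So the restriction of
$\Psi_\tau$ to $W\times\{w\}$ is a coframe, which defines an $\omega$-tame
almost complex structure $J_{w,\tau}$. These structures form a compact family
and equal $i$ outside~$K$. We have $J_{w,0}=J$, and $\phi(\,\cdot\,,w)$ is a
$J_{w,1}$-holomorphic chart on the $\varepsilon$-ball about~$w$.

If $u$ maps the waist of $C_p$ to a set of diameter less than $\varepsilon/2$,
this set has a centre of mass $w(u)$, see~\cite{karc77}. It is the unique
nearby point $w$ for which $\phi(u,w)$ has mean zero on the waist. It depends
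smoothly on~$u$, and its variation satisfies $|\dot w|\leq 2\|\dot u\|_{C^0}$.

By Lemma~\ref{lem:neck} we can choose $\rho$ such that for $|t|<\rho^2$ and
$|m|\leq 2R+7$ every $J_{w,\tau}$-holomorphic map over $C_p$ sends the neck of
radius $\rho$ to a set of diameter less than $\varepsilon/4$. Choose a smooth
function $\tau\co P\ra[0,1]$ with support in $\{|t|<\rho^2/4,\ |m|<2R+7\}$ and
equal to $1$ on $\{|t|\leq\rho^2/8,\ |m|\leq 2R+6\}$. Our equation is
\begin{equation}
\label{eqn:CR}
F(u):=\bigl((u,w(u))^*\Psi_\tau\bigr)^{0,1}=0.
\end{equation}
It says that $u$ is $J_{w(u),\tau}$-holomorphic. Where $u$ misses $K$ we have
$F(u)=\DB v$, and this defines $F$ at infinity. If $\tau=0$, the point $w(u)$
is not needed. If $\tau>0$, we restrict to maps for which it is defined; by
the choice of~$\rho$, solutions stay away from the boundary of that set of
maps.

We use three {\bf families} of curves~$C_b$, with parameter $b$ in a compact
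manifold~$B$:
\begin{itemize}
\item[(i)] all conics, with $B=P$ and $\tau=\tau(p)$;
\item[(ii)] the nodal conics $C_{\sigma(m)}$, with
$(m,\theta)\in B=X\times[0,1]$ and $\tau=\theta\cdot\tau(\sigma(m))$;
\item[(iii)] either family of lines, with $B=Y$ and $\tau=0$.
\end{itemize}
Pull-backs of these to compact manifolds will also be called families. The
{\bf moduli space} $\MM$ of a family consists of the pairs $(b,u)$, where $u$
is a solution of \eqref{eqn:CR} over $C_b$ with $|v|\leq R$. It carries the
topology of uniform convergence of sections of~$\WW$.

\section{From the nodal conics to the extension}
\label{section:extension}
In Section~\ref{section:transversality} the moduli space of each family will
be turned into a class in $\pi^0(B)$. What we need about these classes is
contained in the following statement, which we assume for the moment.

\begin{prop}
\label{prop:splitting}
There are classes $U\in\pi^0(P)$ and $U_1,U_2\in\pi^0(Y)$ that restrict to $1$
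on $\{c=\infty\}$ and satisfy
\[ (1+x)\cdot\sigma^*U=\pr_1^*U_1\cdot\pr_2^*U_2\quad\text{in }\pi^0(X).\]
\end{prop}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Write $U=1+\delta$ and $U_k=1+\delta_k$. The classes $x$, $\sigma^*\delta$ and
$\pr_k^*\delta_k$ vanish on $\CP^1\times\CP^1\times\{\infty\}$. As $n\geq 3$,
the sphere $S$ is connected and covered by two open discs. Each of our classes
vanishes over either disc, so the product of any two of them is zero.
Proposition~\ref{prop:splitting} therefore reads
\[ x+\sigma^*\delta=\pr_1^*\delta_1+\pr_2^*\delta_2.\]

All terms are classes on the stable summand $(\CP^1\times\CP^1)_+\wedge S$
of~$X_+$. Compose them with the map $j\wedge 1$ from $S^4\wedge S=S^{2n}$,
where $j$ is as in Section~\ref{subsection:segre}. The right-hand side becomes
zero, and the first term becomes $\pm x\in\pi^s_{2n}$. Hence
$x=\mp\delta\circ(s\wedge 1)$. Lemma~\ref{lem:toda} gives the remaining
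assertions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extension}]
It suffices to show that $x=0$. We use the structure of the stable stems as
recorded in \cite[Table~1 and Figure~1]{iwx20}. In all eight dimensions we have
$2\pi^s_{2n}=0$, so we may work $2$-locally. The indeterminacy
$x'\pi_2^s+2\pi^s_{2n}$ of the bracket $\langle x',\eta,2\rangle$ is zero,
since $\pi_2^s$ is generated by~$\eta^2$.

In six of the cases, the kernel of $\eta$ on $\pi^s_{2n-2}$ is generated by
the following multiple of the Hopf class~$\nu$:
\[ \begin{array}{c|cccccc}
2n & 8 & 14 & 24 & 28 & 32 & 58\\ \hline
\text{generator} & \nu^2 & 0 & \nu\bar\sigma & \nu^2\bar\kappa & 0 & 0
\end{array}\]
For $x'=x''\nu$ the bracket contains $x''\langle\nu,\eta,2\rangle$, which
vanishes because $\pi_5^s=0$. So $x=0$.

For $2n=16$, multiplication by $\eta$ is injective on $\pi^s_{16}$, and
$\eta x=0$.

For $2n=22$, the group $\pi^s_{20}$ is generated by $\bar\kappa$, and
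$\eta\bar\kappa\neq 0$. Hence $x'=2k\bar\kappa$ for some~$k$, and
$x=k\bar\kappa\langle 2,\eta,2\rangle=k\eta^2\bar\kappa$. Since
$\eta^3\bar\kappa\neq 0$ and $\eta x=0$, the number $k$ is even and $x=0$.
\end{proof}

\begin{rem}
Multiplication by $\eta$ is also injective on $\pi_8^s$. So for $2n=10$ we
obtain $x\in 2\pi^s_{10}=\Z/3$, and the cube of every contactomorphism of
$(S^9,\xist)$ extends over the ball.
\end{rem}

\begin{proof}[Proof of Corollary~\ref{cor:infinite}]
The $\alpha$-invariant is the image of $x$ in $\pi_{2n}(KO)$. For
$2n\equiv 2$ mod~$8$, the torsion class $x'$ maps to zero in
$\pi_{2n-2}(KO)=\Z$. So the image of $x$ lies in $2\pi_{2n}(KO)=0$. Homotopy
spheres with non-zero $\alpha$-invariant exist in these dimensions,
see~\cite{css18}.

The class $\eta_j$ is detected by $h_1h_j$ in the Adams spectral
sequence~\cite{maho77}, and it is represented by a homotopy sphere because its
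degree is divisible by~$4$. The image of the $\mathrm{J}$-homomorphism in this
stem consists of $\eta$-multiples. These have Adams filtration at least $3$,
since no element of the stem $2^j-1$ has Hopf invariant one. So if $\Sigma_K$
represented~$\eta_j$, then $x$ would be detected by $h_1h_j$. Now
$h_1^2h_j\neq 0$, see~\cite[Section~3.4]{rave86}, and this class is not hit by
a differential, as there is nothing of filtration at most $1$ in the stem
$2^j+2$. It would follow that $\eta x\neq 0$.
\end{proof}

\section{Compactness}
\label{section:compactness}
No bubbling analysis is needed, because $\omega$ is exact and
Proposition~\ref{prop:bound} provides a $C^0$-bound.

\begin{proof}[Proof of Lemma~\ref{lem:neck}]
Consider a holomorphic map $[-T,T]\times S^1\ra W_0$. Let $a(r)$ be the
symplectic area of its restriction to $[-T+r,T-r]\times S^1$, and $\ell(r)$
the total length of the two boundary curves. A primitive of $\omega$ is
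bounded on~$W_0$, so Stokes's theorem gives $a\leq c_1\ell$. Taming and the
Cauchy--Schwarz inequality give $\ell^2\leq-c_2a'$. The constants depend only
on $W_0$ and the family. Hence $(1/a)'\geq 1/c_3$ as long as $a>0$, and so
$a(r)\leq c_3/r$. In the same way, a disc has area at most $c_3/r$ on the
concentric disc whose radius is smaller by the factor~$e^{-r}$.

Now (a) follows from the mean value inequality \cite[Lemma~4.3.1]{mcsa04}. For
$t\neq 0$, part (b) follows from the diameter estimate for long cylinders of
small energy \cite[Lemma~4.7.3]{mcsa04}. For $t=0$ it follows from~(a).
\end{proof}

\begin{prop}
\label{prop:compact}
The moduli space $\MM$ of any family is compact. Convergence in $\MM$ implies
$C^\infty$-convergence away from the nodes.
\end{prop}

\begin{proof}
Given a sequence $(b_l,u_l)$, we may assume that $b_l$ converges to some $b$
and that the almost complex structures converge. Over a compact subset
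of~$\C^n$, the maps $u_l$ take values in a fixed compact subset of~$W$, so
Lemma~\ref{lem:neck}(a) applies. Outside the ball of radius $R+1$ the $v_l$
are bounded and holomorphic. By elliptic regularity, a subsequence converges
with all derivatives away from the node of~$C_b$, if there is one.

Near a node, apply Lemma~\ref{lem:neck}(b) to~$u_l$ if the node lies
in~$\C^n$, and to $v_l$ otherwise. It shows that the limit is continuous at
the node and that the convergence is uniform. The area estimate above and
removal of singularities show that the limit is holomorphic on each branch.
The centres of mass converge to that of the limit, which therefore
solves~\eqref{eqn:CR}.
\end{proof}

\section{Transversality}
\label{section:transversality}
We work with maps of class $W^{1,q}$, $q>2$, which on a nodal curve are
required to be continuous at the node.

\subsection{The linearised equation}
Let $\dot u$ be a variation of a map over a fixed curve~$C_b$, and $\dot w$
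the induced variation of~$w(u)$. We describe it by the function
\[ \xi=\Psi_\tau(\dot u,\dot w)\co C_b\lra\C^n,\]
which equals $\dot v$ where $u$ misses~$K$. The map $\dot u\mapsto\xi$ is the
sum of a pointwise isomorphism and an operator of finite rank whose $C^0$-norm
is $O(\varepsilon)$. So it is an isomorphism onto $W^{1,q}(C_b,\C^n)$. By
Cartan's formula, the linearisation of $F$ is
\[ \DB\xi+A\xi,\qquad
A\xi=\bigl((u,w)^*(i_{(\dot u,\dot w)}d\Psi_\tau)\bigr)^{0,1}.\]
The operator $A$ is compact. The form $A\xi$ vanishes where $u$ misses~$K$. It
also vanishes where $\tau\chi=1$, because there $d\Psi_\tau=d\Phi^w$ and $w$
is constant along~$C_b$.

Let $E$ be a finite-dimensional real vector space. Let $\lambda$ be a linear
map from $E$ to the smooth $\C^n$-valued fibrewise $(0,1)$-forms on the total
space of the family whose support is disjoint from the nodes. Consider the
{\bf thickened equation} $F(u)=\lambda(e)$ for triples $(b,u,e)$, and the
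Fredholm operators
\[ L_r(\xi,\dot e)=\DB\xi+rA\xi-\lambda(\dot e),\qquad r\in[0,1].\]

\begin{lem}
\label{lem:chart}
On the set of solutions of the thickened equation near $\MM\times\{0\}$,
surjectivity of $L_r$ is an open condition in $(b,u,e,r)$. Where it holds, the
kernels of the $L_r$ form a vector bundle. Where $L_1$ is onto, the solutions
form a smooth manifold that submerses to~$B$, with vertical tangent space
$\ker L_1$.
\end{lem}

\begin{proof}
If the curves near $C_b$ are all smooth or all nodal, we can identify them
with one another by M\"obius transformations that preserve the waist. The
lemma is then the implicit function theorem. What remains is a neighbourhood
of a nodal conic $C_{\sigma(m)}$ in the family~(i). Choose a radius
$\rho'\leq\rho$ so small that $\lambda$ vanishes on the neck of that radius
for all nearby conics. The complement of this neck consists of two discs
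$\{|\zeta_k|\geq\rho'\}\subset\CP^1$ that do not depend on the conic.

Suppose first that $|m|\leq 2R+5$. Then $\tau=1$, and solutions near $\MM$
send the neck into the $\varepsilon$-ball about $w=w(u)$. On the neck, the
equation says that $\phi(u,w)$ is holomorphic. The constant term of its
Laurent series is its mean over the waist, which is zero. Hence
\[ \phi(u,w)=g_1(\zeta_1)+g_2(\zeta_2),\]
where $g_1,g_2$ are holomorphic on the disc of radius $\rho'$ and vanish
at~$0$. This also holds for $t=0$. A solution is therefore the same thing as a
tuple $(p,u_1,u_2,w,g_1,g_2,e)$, where $u_1,u_2$ solve the thickened equation
for $J_{w,1}$ on the two discs and
\begin{equation}
\label{eqn:match}
\begin{aligned}
\phi(u_1(\zeta),w)&=g_1(\zeta)+g_2(t/\zeta),\\
\phi(u_2(\zeta),w)&=g_2(\zeta)+g_1(t/\zeta)
\end{aligned}
\qquad\text{for }|\zeta|=\rho'.
\end{equation}
We take $u_k$ and $g_k$ of class $W^{1,q}$ and read \eqref{eqn:match} in the
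space of boundary values. The operator $g\mapsto g(t/\,\cdot\,)$ depends
holomorphically on $t$, in the operator norm, for $|t|<(\rho')^2$. So the
solutions are the zeros of a smooth map on a Banach manifold, and this
description includes $t=0$.

On the neck we have $\xi=\Phi(\dot w)+\dot g_1+\dot g_2$. The linearisation of
\eqref{eqn:match} thus says that $\xi$ extends holomorphically over the neck,
with constant term $\Phi(\dot w)$. Both $A$ and $\lambda$ vanish on the neck,
and $\DB$ is surjective there. Hence the linearised problem on the two discs,
with $A$ replaced by~$rA$, has the same kernel and cokernel as~$L_r$. These
problems form a norm-continuous family of Fredholm operators, and the lemma
follows in this case.

Now suppose that $|m|>2R+5$ or $m\notin\C^n$. For small $\rho'$ the image of
the neck misses~$K$, and so does $w(u)$ if it is needed at all. The equation
is then that for~$J$, and on the neck we have
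$v=g_0+g_1(\zeta_1)+g_2(\zeta_2)$ with $g_0\in\C^n$. The same argument applies
with $g_0$ in place of~$w$.

By elliptic regularity, evaluation at points other than the nodes is smooth in
each of these charts. By unique continuation, or simply because the kernels
are finite-dimensional spaces of continuous functions, finitely many such
evaluations give, together with $(b,e)$, a local embedding of the solution
space. So the charts are smoothly compatible. The same evaluations show that
the local topologies on the bundles $\ker L_r$ agree.
\end{proof}

\subsection{The class of a family}
Smooth forms supported away from the nodes are dense in~$L^q$. By
Lemma~\ref{lem:chart} and Proposition~\ref{prop:compact}, we can therefore
choose $\lambda$ such that $L_r$ is onto at all points of~$\MM$ and for
all~$r$. Let $N$ be a small, relatively compact, open neighbourhood of
$\MM\times\{0\}$ in the solution space of the thickened equation.

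Choose probability measures $\mu_b$ on $C_b$, given by smoothly varying
$2$-forms supported away from the nodes. We also allow the Dirac measure at a
smoothly varying point, and convex combinations of such measures. Define
\[ f\co N\lra B\times\C^n\times E,\qquad
f(b,u,e)=\Bigl(b,\int v\,d\mu_b,\,e\Bigr).\]
By Proposition~\ref{prop:bound}, every solution of \eqref{eqn:CR} with
$\int v\,d\mu_b=0$ lies in~$\MM$. Hence $f$ is proper over the product of $B$
with a small ball about the origin of $\C^n\times E$.

Since $C_b$ has arithmetic genus zero, $\DB$ is surjective and its kernel
consists of the constants. So
$(\xi,\dot e)\mapsto(\int\xi\,d\mu_b,\dot e)$ is an isomorphism
$\ker L_0\ra\C^n\oplus E$. The bundle $\ker L_r$ over $N\times[0,1]$
identifies $\ker L_0$ with the vertical tangent bundle $\ker L_1$ of
$N\ra B$, uniquely up to homotopy. This makes $f$ a framed map. Its class in
$\pi^0(B)$ is the {\bf class of the family}.

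This class does not depend on the choices. Two systems of measures are joined
by a linear homotopy, during which $f$ remains proper over a small ball. Two
choices of $\lambda$ are compared through their direct sum. If we add a summand
$\lambda'\co E'\ra\Omega^{0,1}$, the old manifold $N$ is the transverse zero
set of $e'$ in the new one. For each~$r$, the new $\ker L_r$ maps onto $E'$
with the old one as kernel, so the framings agree. Finally, since $N\ra B$ is
a submersion, the class is natural under pull-back of families.

\subsection{The nodal conics}
We can now prove the formula used in Section~\ref{section:extension}.

\begin{proof}[Proof of Proposition~\ref{prop:splitting}]
Let $U$ be the class of the family~(i), and let $U_1,U_2$ be those of the two
families~(iii). Over $\{c=\infty\}$ the solutions are the constant maps~$v$,
and $A=0$. We may take $E=0$ there, and $f$ is the identity. So the three
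classes restrict to~$1$.

The family (ii) shows that $\sigma^*U$ is the class of the family of nodal
conics over $X$ with $\tau=0$. We compute this class, and the classes
$\pr_k^*U_k$ of the two lines through~$m$, with the Dirac measure at~$m$.

For the $k$th line choose $\lambda_k\co E_k\ra\Omega^{0,1}$, vanishing
near~$m$, such that all $L_r$ are already onto on the subspace
$\{\xi(m)=0\}$. Write $\KK^k_r$ for the kernel on that subspace. Then
$\KK^k_0\cong E_k$, and there are exact sequences
\begin{equation}
\label{eqn:kernels}
0\lra\KK_r^k\lra\ker L_r\stackrel{\xi(m)}{\lra}\C^n\lra 0.
\end{equation}
For $r=1$ we have $\xi(m)=\Phi(\dot u(m))$. So evaluation at $m$ is a
submersion $\ev_k\co N_k\ra\WW$ with vertical tangent bundle~$\KK^k_1$. The
bundles $\KK_r^k$ frame the map
\[ (\ev_k,e_k)\co N_k\lra\WW\times E_k,\]
which is proper over a neighbourhood of $\widehat W\times\{0\}$. Let
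$\gamma_k\in\pi^0(\widehat W)$ be the restriction of its class. The composite
of this map with \eqref{eqn:W} is the map $f$ for the $k$th line, and
\eqref{eqn:kernels} shows that the framings agree. Thus
\[ \pr_k^*U_k=h_!\gamma_k.\]

For the nodal conic use $\lambda_1$ on the first line and $\lambda_2$ on the
second. Near the locus $\{v(m)=0,\,e=0\}$, the thickened moduli space is the
transverse fibre product $N_1\times_{\WW}N_2$. For each~$r$, the kernel of
$L_r$ is the fibre product of the two kernels over~$\C^n$, that is, an
extension of $\C^n$ by $\KK^1_r\oplus\KK^2_r$. So the framing is that of the
fibre product, followed by~\eqref{eqn:W}, and
\[ \sigma^*U=h_!(\gamma_1\gamma_2).\]

Since $h$ is a homotopy equivalence, we can write $\gamma_k=h^*\gamma_k'$.
Then $\pr_k^*U_k=(1+x)\gamma_k'$ and $\sigma^*U=(1+x)\gamma_1'\gamma_2'$, which
gives the formula.
\end{proof}

\section{A family that does not extend}
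\label{section:family}
Write $M^k=S^{k-1}\cup_7e^k$. For a based space $Z$ and $k\geq 4$ there is a
natural exact sequence
\begin{equation}
\label{eqn:UCT}
0\lra\pi_k(Z)/7\lra[M^k,Z]\lra\{a\in\pi_{k-1}(Z)\co 7a=0\}\lra 0.
\end{equation}
A based family $g\co M^7\ra\Diff_\partial(D^{12})$ of diffeomorphisms fixed
near the boundary defines a disc bundle $E_g\ra M^8$ with trivialised
boundary. Its vertical tangent bundle gives a relative class
\[ T(g)\in\widetilde{KO}(M^8\wedge S^{12})=\widetilde{KO}(M^{20})=\Z/7.\]

\begin{lem}
\label{lem:g}
There is such a family with $T(g)\neq 0$.
\end{lem}

\begin{proof}
Localised at~$7$, the groups $\pi_8(BO)$ and
$\pi_8(B\Top)\cong\pi_8(G/\Top)$ are free of rank one. The cokernel of the map
between them is the $7$-part of $\pi_7(\Top/O)=\Z/28$. By~\eqref{eqn:UCT}, the
generator of $[M^8,BO]=\Z/7$ is therefore trivial in $[M^8,B\Top]$, and it
lifts to $\Top/O$. It lifts further to $\Top(12)/O(12)$, since the
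stabilisation map is at least $12$-connected \cite[Essay~V]{kisi77}.

Compose this lift with an Adams map $M^{20}\ra M^8$, which exists and induces
an isomorphism in $K$-theory by~\cite{cone86}. We obtain a map
$M^{20}\ra\Top(12)/O(12)$ that is non-zero in $[M^{20},BO]$. Morlet's theorem
gives an equivalence
\[ B\Diff_\partial(D^{12})\simeq\Omega_0^{12}\bigl(\Top(12)/O(12)\bigr),\]
under which the map to $\Omega^{12}BO(12)$ classifies the vertical tangent
bundle, see \cite{bula74,kisi77}. The adjoint of our map is the required
family.
\end{proof}

The cotangent lifts of the diffeomorphisms $g_b$, $b\in M^7$, are
contactomorphisms
\[ \tilde g_b(q,p)=\Bigl(g_b(q),\frac{(Dg_b)^{-T}p}{|(Dg_b)^{-T}p|}\Bigr)\]
of the unit cotangent bundle $D^{12}\times S^{11}$, equal to the identity near
the boundary. The fibre $\{0\}\times S^{11}$ is Legendrian. So, for a small
enough disc, $D^{12}\times S^{11}$ embeds as a neighbourhood of any Legendrian
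sphere $\Lambda\subset(S^{23},\xist)$. Extending $\tilde g_b$ by the identity,
we obtain contactomorphisms $\varphi_b$ of~$S^{23}$.

Let $V=D^{24}\cup(D^{12}\times D^{12})$ be the result of attaching a handle
along this embedding. It is a Weinstein domain homotopy equivalent to~$S^{12}$.
The class of $TV$ in $\widetilde K(S^{12})\cong\pi_{11}(\mathrm{U})$ is the
rotation class of~$\Lambda$. Every rotation class is realised by a Legendrian
immersion~\cite{elmi02}, and a generic such immersion is an embedding. We
choose $\Lambda$ such that $TV$ is a generator. Then the Pontryagin character
of $V$ satisfies
\begin{equation}
\label{eqn:ph}
\ph_3(TV)=2\beta\quad\text{for a generator }\beta\in H^{12}(V).
\end{equation}
The quotient $V/\partial V$ has the homotopy type $S^{12}\cup e^{24}$, where
$S^{12}$ comes from the cocore $D^{12}\times\{0\}$.

\begin{lem}
\label{lem:signature}
Take a smooth normal invariant of $V\times D^8$ relative to the boundary, and
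let $\zeta$ be its underlying stable vector bundle over
$S^8\wedge V/\partial V$. If the restriction of $\zeta$ to $S^8\wedge S^{12}$
is not divisible by~$7$, then neither is the surgery obstruction.
\end{lem}

\begin{proof}
Let $\gamma$ generate $H^{20}(S^8\wedge V/\partial V)$, with $\gamma\beta$ the
orientation class. Write $\ph_5(\zeta)=a\gamma$ and
$\ph_8(\zeta)=b\gamma\beta$. Then $a$ is an integer prime to~$7$. In terms of
the Bernoulli numbers, the $L$-class and the $\hat A$-class are given by
\[ \log L=\sum_k\ell_k\ph_k,\quad
\ell_k=2^{2k}(2^{2k-1}-1)\frac{B_{2k}}{2k},\qquad
\log\hat A=-\sum_k\frac{B_{2k}}{4k}\ph_k.\]
By~\eqref{eqn:ph} we have $L(V)=1+2\ell_3\beta$ and
$\hat A(V)=1-\beta/252$. The index theorem on the spin manifold $V\times D^8$
shows that $\langle\ph(\zeta)\hat A(V),[V\times D^8]\rangle=b-a/252$ is an
integer.

Cup products vanish on a suspension, so
$L(\zeta)-1=\ell_5a\gamma+\ell_8b\gamma\beta$. Up to sign, eight times the
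surgery obstruction is
\[ \bigl\langle L(V)(L(\zeta)-1),[V\times D^8]\bigr\rangle
=\ell_8\Bigl(b-\frac{a}{252}\Bigr)
+a\Bigl(\frac{\ell_8}{252}+2\ell_3\ell_5\Bigr).\]
Now
\[ \ell_3=\frac{496}{63},\qquad\ell_5=\frac{2^8\cdot 511}{33},\qquad
\ell_8=-\frac{2^{11}\cdot 32767\cdot 3617}{255}.\]
Modulo $7$ this gives $7\ell_3\equiv 3$, $\ell_5/7\equiv 1$ and
$\ell_8/7\equiv 4$. The first summand is therefore divisible by~$7$, and the
second is congruent to $a(4+6)\not\equiv 0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
Suppose that the family $\varphi_b$ extends over~$D^{24}$. We may assume that
the extension is the identity at the base point. Polar decomposition deforms
$\tilde g_b$ to the family
\[ (q,p)\longmapsto\bigl(g_b(q),R_b(q)p\bigr),\]
where $R_b(q)$ is the orthogonal part of $Dg_b(q)$. Since restriction to the
boundary is a fibration, the deformed family extends over $D^{24}$ as well,
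and we can make the extension a product in a collar. The displayed formula
also extends it over the handle $D^{12}\times D^{12}$. Together these give a
family of diffeomorphisms of $V$ fixing~$\partial V$, and hence a bundle
$\mathcal E\ra M^8$ with fibre $V$ and trivialised boundary. The cocores form
a copy of $E_g$ in~$\mathcal E$, whose normal bundle is its own vertical
tangent bundle. So the vertical tangent bundle of $\mathcal E$ restricts on
$E_g$ to the class $2T(g)\neq 0$.

For $12<k\leq 33$ and $k\neq 23$, the group $\pi_k(S^{12})$ is finite of order
prime to~$7$, see~\cite{toda62}. The pair $(V,\partial V)$ has cells in
dimensions $12$ and~$24$. So the space of self-maps of $V$ fixing $\partial V$
has $\pi_6$ and $\pi_7$ finite of order prime to~$7$. By~\eqref{eqn:UCT} there
is a fibre homotopy equivalence $H\co\mathcal E\ra M^8\times V$ that is the
identity on the boundary and over the base point. Likewise
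$[M^8,\Omega^{12}V]=0$. So $H|_{E_g}$ is homotopic, relative to the boundary,
to a fibre homotopy equivalence onto $M^8\times D^{12}\times\{0\}$.

The pair $(\mathcal E,H)$ defines a map from $M^8$ into the first term of the
surgery fibration \cite{quin70}, \cite[Section~17A]{wall99}
\[ \widetilde{\mathcal S}_\partial(V)\lra\Map_*(V/\partial V,G/O)\lra
\mathbb L,\qquad\pi_i(\mathbb L)=L_{24+i}(\Z).\]
Its normal invariant $\mathfrak n\in[M^8,\Map_*(V/\partial V,G/O)]$ maps to
zero in $[M^8,\mathbb L]$. Up to sign, the stable vector bundle underlying
$\mathfrak n$ pulls back under $H$ to the difference of the vertical tangent
bundle of $\mathcal E$ and $H^*TV$. Its restriction to $M^8\wedge S^{12}$ is
therefore $\pm 2T(g)\neq 0$.

The groups $\pi_{19}(G/O)$ and $\pi_{31}(G/O)$ are finite of order prime
to~$7$, and hence so is $\pi_7\Map_*(V/\partial V,G/O)$.
By~\eqref{eqn:UCT}, the class $\mathfrak n$ is the reduction of a class
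in~$\pi_8$, that is, of a normal invariant of $V\times D^8$ relative to the
boundary. The bundle underlying this normal invariant is not divisible by $7$
on $S^8\wedge S^{12}$. Its surgery obstruction is divisible by~$7$, because
$L_{32}(\Z)/7$ injects into $[M^8,\mathbb L]$. This contradicts
Lemma~\ref{lem:signature}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{abou12}
{\sc M. Abouzaid},
Framed bordism and Lagrangian embeddings of exotic spheres,
{\it Ann. of Math.~(2)\/} {\bf 175} (2012), 71--185.

\bibitem{aack25}
{\sc M. Abouzaid, D. \'Alvarez-Gavela, S. Courte and T. Kragh},
Normal invariant of nearby Lagrangians via twisted derivative,
arXiv:2505.12515.

\bibitem{bakl19}
{\sc R. H. Bamler and B. Kleiner},
Ricci flow and contractibility of spaces of metrics,
arXiv:1909.08710.

\bibitem{bgz19}
{\sc K. Barth, H. Geiges and K. Zehmisch},
The diffeomorphism type of symplectic fillings,
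{\it J. Symplectic Geom.} {\bf 17} (2019), 929--971.

\bibitem{bula74}
{\sc D. Burghelea and R. Lashof},
The homotopy type of the space of diffeomorphisms I, II,
{\it Trans. Amer. Math. Soc.} {\bf 196} (1974), 1--50.

\bibitem{cks18}
{\sc R. Casals, A. Keating and I. Smith},
Symplectomorphisms of exotic discs (with an appendix by S.~Courte),
{\it J. \'Ec. polytech. Math.} {\bf 5} (2018), 289--316.

\bibitem{cerf68}
{\sc J. Cerf},
{\it Sur les diff\'eomorphismes de la sph\`ere de dimension trois\/}
$(\Gamma_4=0)$,
Lecture Notes in Math. {\bf 53}, Springer-Verlag, Berlin (1968).

\bibitem{cerf70}
{\sc J. Cerf},
La stratification naturelle des espaces de fonctions diff\'erentiables
r\'eelles et le th\'eor\`eme de la pseudo-isotopie,
{\it Publ. Math. Inst. Hautes \'Etudes Sci.} {\bf 39} (1970), 5--173.

\bibitem{cone86}
{\sc F. R. Cohen and J. A. Neisendorfer},
Note on desuspending the Adams map,
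{\it Math. Proc. Cambridge Philos. Soc.} {\bf 99} (1986), 59--64.

\bibitem{css18}
{\sc D. Crowley, T. Schick and W. Steimle},
The Gromoll filtration, Toda brackets and positive scalar curvature,
{\it J. Topol.} {\bf 11} (2018), 1077--1111.

\bibitem{drev15}
{\sc G. Dimitroglou Rizell and J. D. Evans},
Exotic spheres and the topology of symplectomorphism groups,
{\it J. Topol.} {\bf 8} (2015), 586--602.

\bibitem{elia92}
{\sc Ya. Eliashberg},
Contact $3$-manifolds twenty years since J.~Martinet's work,
{\it Ann. Inst. Fourier (Grenoble)\/} {\bf 42} (1992), 165--192.

\bibitem{elmi02}
{\sc Ya. Eliashberg and N. Mishachev},
{\it Introduction to the $h$-Principle},
Grad. Stud. Math. {\bf 48},
American Mathematical Society, Providence, RI (2002).

\bibitem{elmi21}
{\sc Ya. Eliashberg and N. Mishachev},
The space of tight contact structures on $\R^3$ is contractible,
arXiv:2108.09452.

\bibitem{geze10}
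{\sc H. Geiges and K. Zehmisch},
Eliashberg's proof of Cerf's theorem,
{\it J. Topol. Anal.} {\bf 2} (2010), 543--579.

\bibitem{hatr06}
{\sc B. Hajduk and A. Tralle},
Exotic smooth structures and symplectic forms on closed manifolds,
arXiv:math/0612586.

\bibitem{hatc83}
{\sc A. E. Hatcher},
A proof of the Smale conjecture, $\Diff(S^3)\simeq\mathrm{O}(4)$,
{\it Ann. of Math.~(2)\/} {\bf 117} (1983), 553--607.

\bibitem{iwx20}
{\sc D. C. Isaksen, G. Wang and Z. Xu},
Stable homotopy groups of spheres,
{\it Proc. Natl. Acad. Sci. USA\/} {\bf 117} (2020), 24757--24763;
arXiv:2001.04247.

\bibitem{karc77}
{\sc H. Karcher},
Riemannian center of mass and mollifier smoothing,
{\it Comm. Pure Appl. Math.} {\bf 30} (1977), 509--541.

\bibitem{kemi63}
{\sc M. A. Kervaire and J. W. Milnor},
Groups of homotopy spheres~I,
{\it Ann. of Math.~(2)\/} {\bf 77} (1963), 504--537.

\bibitem{kisi77}
{\sc R. C. Kirby and L. C. Siebenmann},
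{\it Foundational Essays on Topological Manifolds, Smoothings, and
Triangulations},
Ann. of Math. Stud. {\bf 88}, Princeton University Press (1977).

\bibitem{liul63}
{\sc A. Liulevicius},
A theorem in homological algebra and stable homotopy of projective spaces,
{\it Trans. Amer. Math. Soc.} {\bf 109} (1963), 540--552.

\bibitem{maho77}
{\sc M. Mahowald},
A new infinite family in ${}_2\pi_*^s$,
{\it Topology\/} {\bf 16} (1977), 249--256.

\bibitem{mcdu91}
{\sc D. McDuff},
Symplectic manifolds with contact type boundaries,
{\it Invent. Math.} {\bf 103} (1991), 651--671.

\bibitem{mcsa04}
{\sc D. McDuff and D. Salamon},
{\it $J$-holomorphic Curves and Symplectic Topology},
Amer. Math. Soc. Colloq. Publ. {\bf 52},
American Mathematical Society, Providence, RI (2004).

\bibitem{pomm75}
{\sc Ch. Pommerenke},
{\it Univalent Functions},
Vandenhoeck \& Ruprecht, G\"ottingen (1975).

\bibitem{posm24}
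{\sc N. Porcelli and I. Smith},
Bordism of flow modules and exact Lagrangians,
arXiv:2401.11766.

\bibitem{quin70}
{\sc F. Quinn},
A geometric formulation of surgery,
in: {\it Topology of Manifolds\/} (Athens, GA, 1969),
Markham, Chicago (1970), 500--511.

\bibitem{rave86}
{\sc D. C. Ravenel},
{\it Complex Cobordism and Stable Homotopy Groups of Spheres},
Academic Press, Orlando, FL (1986).

\bibitem{toda62}
{\sc H. Toda},
{\it Composition Methods in Homotopy Groups of Spheres},
Ann. of Math. Stud. {\bf 49}, Princeton University Press (1962).

\bibitem{wall99}
{\sc C. T. C. Wall},
{\it Surgery on Compact Manifolds}, 2nd edition,
Math. Surveys Monogr. {\bf 69},
American Mathematical Society, Providence, RI (1999).

\bibitem{zhou26}
{\sc Z. Zhou},
Symplectic $\CP^n$ recognition and filling rigidity via Rabinowitz Floer
homology,
arXiv:2611.23833.

\end{thebibliography}
\end{document}
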